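\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=3.4cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mtheorem}{Theorem}
\renewcommand*{\themtheorem}{\Alph{mtheorem}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}

\title[On the number of zeros of Abelian integrals]{On the number of zeros of Abelian integrals:\\ a quartic lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The infinitesimal Hilbert 16th problem asks how many zeros an Abelian integral can have. For Hamiltonians of degree $n+1$ and perturbations of degree $n$, the known lower bounds have order $n^2$ on one period annulus and $n^2\log^2n$ on all the annuli together. We construct Abelian integrals with $(1-o(1))n^4/8000$ simple zeros on a single period annulus. For perturbations of any degree $m\ge n$ we obtain a lower bound of order $n^3m$, which exceeds the dimension of the space of integrals by a factor of order $n^2$. The proof cancels the first terms in the expansion of the averaged function and evaluates the remainder by residues. One set of cancellations then produces zeros at many different scales.
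\end{abstract}

\maketitle

\section{Introduction}

A classical way to create limit cycles is to perturb a Hamiltonian system,
\begin{equation}\label{eq:sys}
\left\{\begin{array}{l}
\dot x=\phantom{-}H_y(x,y)+\epsilon B(x,y),\\[4pt]
\dot y=-H_x(x,y)-\epsilon A(x,y),
\end{array}\right.
\end{equation}
where $H$, $A$ and $B$ are real polynomials. An \emph{oval} of $H$ is a compact connected component of a level set that contains no critical point. A \emph{period annulus} is a continuous family of ovals $\gamma(h)\subset\{H=h\}$, with $h$ in an open interval. On such a family, the first order averaged function of \eqref{eq:sys} is, up to sign, the \emph{Abelian integral}
\begin{equation}\label{eq:ab}
I(h)=\oint_{\gamma(h)}\omega,\qquad \omega=A\,dx+B\,dy.
\end{equation}

Write $\deg\omega=\max\{\deg A,\deg B\}$. Let $\mathcal Z(n,m)$ be the maximum number of isolated zeros of \eqref{eq:ab} on one period annulus when $\deg H\le n+1$ and $\deg\omega\le m$, and put $\mathcal Z(n)=\mathcal Z(n,n)$. Estimating the number of zeros of \eqref{eq:ab} is Arnold's infinitesimal, or weak, Hilbert 16th problem, see \cite{Arn,CLT}. Varchenko \cite{Var} and Khovanskii \cite{Kho} proved that $\mathcal Z(n,m)$ is finite. Binyamini, Novikov and Yakovenko \cite{BNY} gave a double exponential upper bound, and Binyamini and Dor \cite{BD} gave an explicit bound that is linear in $m$.

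Lower bounds have stayed close to the number of parameters. For $m\ge n$ and a fixed annulus, the integrals \eqref{eq:ab} form a vector space of dimension at most
\[
d(n,m)=\frac{n(2m-n+1)}{2},
\]
see Lemma \ref{lem:dim}. Ilyashenko \cite{Ily69,Ily02} showed that $\mathcal Z(n)\ge d(n,n)-1$. For some elliptic Hamiltonians the number of zeros is smaller than the dimension of the space of integrals \cite{Pet}. This Chebyshev property does not always hold \cite{GI}, but all the lower bounds for $\mathcal Z(n)$ that we know are quadratic. Using many period annuli at once, Christopher and Lloyd \cite{CL} obtained of the order of $n^2\log n$ limit cycles, and Qin and Sun \cite{QS} recently reached the order $n^2\log^2n$.

Faster growth has been found outside the Hamiltonian setting. Liu, Qin and Sun \cite{LQS} obtained of the order of $n^{2.22}$ limit cycles near a polycycle. Lundberg \cite{Lun}, in the work closest to ours, obtained $[n/12]^4$ nested limit cycles, where $[\,\cdot\,]$ is the integer part. His unperturbed field is a Hamiltonian field multiplied by a polynomial $V$. The averaged function is then $\oint\omega/V$, and it oscillates because a complex pole of $\omega/V$ moves with $h$. A polynomial form has no finite poles, so that result gives no bound for Abelian integrals.

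This leaves open whether the number of zeros of Abelian integrals is quadratic up to logarithms, and whether on one annulus it is at most a constant multiple of $d(n,m)$. The aim of this work is to answer both questions in the negative.

Our method partly resembles the approach of Gasull, Rond\'on and da Silva \cite{GRS} to piecewise holomorphic systems. They use the complex structure to compute the expansion of the displacement map, cancel its first coefficients with the free parameters, and then find limit cycles at widely separated scales. There, as in the usual degenerate Andronov--Hopf bifurcation, each cancelled coefficient yields one limit cycle. We arrange that $k$ cancelled coefficients yield about $k/2$ zeros at each of $N$ scales. Our tools are the following.

\begin{itemize}
\item A Hamiltonian that is cubic in a variable transversal to the ovals. The inverse of the cubic is a superposition of simple fractions. This lets us compute by residues, with branch points in the role of the missing poles.

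\item The cancellation of $k$ moments of the perturbation, which play the part of the Lyapunov quantities. After it, the integral at each scale no longer feels the other scales.

\item A Blaschke product with $N$ zeros in geometric progression, which creates the scales. We take from \cite{Lun} this device and the idea of making the averaged function behave like the real part of a high power of a moving complex point.

\item A polynomial shear that lowers the degrees from order $n^2$ to order $n$. This step also comes from \cite{Lun}.
\end{itemize}

Our first result concerns the case $m=n$.

\begin{mtheorem}\label{teoA}
Let $C<1/8000$. For every sufficiently large $n$ there is a nonempty open set of real polynomials $H$ of degree $n+1$ with the following property. For some polynomial form $\omega$ of degree at most $n$, the Abelian integral \eqref{eq:ab} has at least $Cn^4$ simple zeros on a single period annulus of $H$. In particular,
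\[
\liminf_{n\to\infty}\frac{\mathcal Z(n)}{n^4}\ge\frac1{8000},
\]
and for small $\epsilon\neq0$ the corresponding system \eqref{eq:sys}, of degree $n$, has at least $Cn^4$ nested hyperbolic limit cycles.
\end{mtheorem}

Since the set of Hamiltonians is open, the usual genericity assumptions on $H$ cannot restore a quadratic bound. Our second result allows perturbations of any larger degree. It shows that in any upper bound for $\mathcal Z(n,m)$ that is linear in $m$, the coefficient of $m$ must grow at least like $n^3$.

\begin{mtheorem}\label{teoB}
For every $C<1/8$ there exists $m_0$ such that
\[
\mathcal Z(n,m)\ge C\left[\frac n{10}\right]^3(2m-n)\qquad\text{for all } n\ge70 \text{ and } m\ge\max\{n,m_0\}.
\]
As a consequence, $\mathcal Z(n,m)\ge n^2\,d(n,m)/4001$ for all sufficiently large $n$ and all $m\ge n$.
\end{mtheorem}

We prove no upper bounds, and we do not know whether $n^4$ is the true order of $\mathcal Z(n)$.

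Section \ref{sec:pre} collects the preliminary results, including Proposition \ref{prop:one}, which describes a single scale. Theorems \ref{teoA} and \ref{teoB} are proved in Sections \ref{sec:A} and \ref{sec:B}. The residue computation that proves Proposition \ref{prop:one} is given in an appendix.

\section{Preliminaries}\label{sec:pre}

We group the auxiliary results in three subsections.

\subsection{The averaging method}

The link between zeros and limit cycles is the Poincar\'e--Pontryagin theorem, see \cite[Part II, Chapter 2]{CLT}.

\begin{proposition}\label{prop:PP}
If $h_0$ is a simple zero of \eqref{eq:ab}, then for small $\epsilon\ne0$ system \eqref{eq:sys} has a hyperbolic limit cycle that tends to $\gamma(h_0)$ as $\epsilon\to0$.
\end{proposition}

We say that a real function $F$ has \emph{at least $\nu$ sign changes} in an interval if this interval contains at least $\nu$ intervals $[h',h'']$, with pairwise disjoint interiors, such that $F(h')F(h'')<0$. This property involves finitely many values of $F$. Hence it passes from a pointwise limit to the approximating functions.

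Consider the cylinder $\mathcal S_L=(\R/2\pi\mathbb Z)\times[-L,L]$, with coordinates $(\theta,v)$. A $C^1$ function $G$ on $\mathcal S_L$ is \emph{admissible} if
\[
G_v>0,\qquad G(\theta,-L)<-1,\qquad G(\theta,L)>1.
\]
In this case, for $|h|<1$ the set $\{G=h\}$ is the graph of a periodic $C^1$ function $v_h(\theta)$. Given a continuous $1$-form $\Omega$ on $\mathcal S_L$, we denote by $I_{G,\Omega}(h)$ its integral along this graph.

\begin{lemma}\label{lem:stab}
Assume that $G$ is admissible and that $I_{G,\Omega}$ has at least $\nu$ sign changes in $(-1,1)$. Then the same holds for every pair close enough to $(G,\Omega)$ in the $C^1\times C^0$ topology.
\end{lemma}

\begin{proof}
Admissibility is an open condition. Since $G_v$ has a positive minimum, $v_h$ depends continuously on $G$ in the uniform norm. So does $v_h'=-G_\theta/G_v$. Hence $I_{G,\Omega}(h)$ depends continuously on $(G,\Omega)$ for each $h$.
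\end{proof}

We say that a polynomial pair $(H,\omega)$ \emph{has $\nu$ oscillations} if there is a smooth embedding $\Phi:\mathcal S_L\to\R^2$ such that $(H\circ\Phi,\Phi^*\omega)$ satisfies the hypotheses of Lemma \ref{lem:stab}.

\begin{lemma}\label{lem:simple}
Assume that $(H,\omega)$ has $\nu$ oscillations, $\deg H\le n+1$ and $\deg\omega\le m$, with $m\ge1$. Let $H^*$ be a polynomial of degree at most $n+1$ close enough to $H$. Then there is a form of degree at most $m$ whose Abelian integral has at least $\nu$ simple zeros on a period annulus of $H^*$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:stab}, $(H^*,\omega)$ has $\nu$ oscillations, with the same $\Phi$. The images under $\Phi$ of the graphs $\{H^*\circ\Phi=h\}$, $|h|<1$, are closed curves on which $dH^*\ne0$. So they form a period annulus of $H^*$.

Let $I(h)$ and $E(h)$ be the integrals of $\omega$ and $x\,dy$ along these ovals. Both are analytic, and $E$ does not vanish because $|E|$ is the enclosed area. Choose a regular value $e$ of $I/E$ so small that $I-eE$ still has at least $\nu$ sign changes. All the zeros of $I-eE=E\cdot(I/E-e)$ are simple, and this function is the Abelian integral of $\omega-e\,x\,dy$.
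\end{proof}

\subsection{The inverse of a cubic}

For $b>0$ consider the increasing cubic
\[
P(v)=\frac b2\,(v^3+3v),
\]
whose complex critical values are $\pm ib$. Since $P(2\sinh r)=b\sinh 3r$, its real inverse is the odd analytic function
\[
\Psi(u)=2\sinh\Big(\frac13\operatorname{arcsinh}\frac ub\Big).
\]
For $t\ge b$ put
\[
W(t)=\frac{2\sqrt3}{\pi}\sinh\Big(\frac13\operatorname{arccosh}\frac tb\Big).
\]
Notice that $W\ge0$, that $W(t)=\mathcal O(t^{1/3})$ at infinity, and that $W(t)\sim w_0\sqrt{t-b}$ as $t\to b$, for some $w_0>0$.

\begin{lemma}\label{lem:rep}
For every real $u$,
\[
\Psi(u)=\int_b^\infty W(t)\,\re\frac1{u-it}\,dt .
\]
\end{lemma}

\begin{proof}
Both sides are odd, so let $u>0$. The function $\Psi$ extends holomorphically to the right half-plane and continuously to its closure, where it is $\mathcal O(|z|^{1/3})$. Integrating $2u\Psi(z)/(z^2-u^2)$ along the boundaries of large half-discs we get
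\[
\Psi(u)=\frac1\pi\int_{-\infty}^\infty\Psi(it)\,\frac{u}{u^2+t^2}\,dt .
\]
The function $\re\Psi(it)$ is even and vanishes for $|t|\le b$. For $t>b$ the boundary value of $\operatorname{arcsinh}(z/b)$ at $it$ is $\operatorname{arccosh}(t/b)+i\pi/2$, and so $\re\Psi(it)=\pi W(t)/2$. Taking real parts gives the result.
\end{proof}

For real $z$ and $\alpha$, define the Taylor coefficients and the remainder
\[
\psi_l(\alpha)=\frac{\Psi^{(l)}(-\alpha)}{l!},\qquad
R_k(z,\alpha)=\Psi(z-\alpha)-\sum_{l=0}^{k-1}\psi_l(\alpha)z^l .
\]
Since $\Psi$ is odd,
\begin{equation}\label{eq:odd}
R_k(-z,-\alpha)=-R_k(z,\alpha).
\end{equation}

\begin{lemma}\label{lem:rem}
Let $k\ge2$. Then
\begin{equation}\label{eq:rem}
R_k(z,\alpha)=z^k\,\re\int_b^\infty\frac{W(t)\,dt}{(\alpha+it)^k\,(z-\alpha-it)} .
\end{equation}
Moreover, there is a constant $C_{b,k}$ such that
\begin{equation}\label{eq:bound}
|R_k(z,\alpha)|\le C_{b,k}\min\{|z|^k,|z|^{k-1}\}\qquad\text{for } z\in\R,\ |\alpha|\le1 .
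\end{equation}
\end{lemma}

\begin{proof}
Put $\varphi=\alpha+it$ and apply Lemma \ref{lem:rep} with $u=z-\alpha$, using
\[
\frac1{z-\varphi}=-\sum_{l=0}^{k-1}\frac{z^l}{\varphi^{l+1}}+\frac{z^k}{\varphi^k(z-\varphi)} .
\]
The real part of each term is $\mathcal O(t^{-2})$, so it is integrable against $W$. Thus $\Psi(z-\alpha)$ is a polynomial in $z$ of degree less than $k$ plus the right-hand side of \eqref{eq:rem}. The latter is at most $|z|^k\int_b^\infty W(t)t^{-k-1}dt$ in absolute value, because $|\varphi|\ge t$ and $|z-\varphi|\ge t$. Hence the polynomial is the Taylor polynomial. This proves \eqref{eq:rem} and the first bound in \eqref{eq:bound}. The second bound follows from $|z|/|z-\varphi|\le1+|\varphi|/t\le2+1/b$ and the convergence of $\int_b^\infty W(t)t^{-k}dt$.
\end{proof}

The contribution of one scale to our Abelian integral will be the function
\begin{equation}\label{eq:J}
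J_k(h)=\int_0^\infty s^{k-3/2}\,R_k\Big(\frac hs,\beta(s)\Big)\,ds,\qquad\text{where}\quad \beta(s)=\frac{1-s}{1+s}.
\end{equation}
By \eqref{eq:bound}, the integrand is $\mathcal O(\min\{s^{-1/2},s^{-3/2}\})$, so the integral converges absolutely. The next result is proved in the appendix.

\begin{proposition}\label{prop:one}
Let $0<c<1/2$. There exist $b>0$, $0<h_1<h_2<1$ and $k_0\ge2$ such that:
\begin{itemize}
\item[(a)] $\psi_l(1)\neq0$ and $\psi_l(-1)\ne0$ for all $l\ge0$;
\item[(b)] for every $k\ge k_0$, the function $J_k$ has at least $ck$ sign changes in $[h_1,h_2]$.
\end{itemize}
\end{proposition}

\subsection{Two results on polynomials}

The first lemma adapts the degree reduction of \cite[Lemma 6]{Lun}. We apply it to the Hamiltonian as well as to the form.

\begin{lemma}\label{lem:shear}
Assume that $(H,\omega)$, with $\omega=A\,dx+B\,dy$, has $\nu$ oscillations and that
\[
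\deg_xH\le d_1,\quad \deg_yH\le6,\quad \deg_xA,\ \deg_xB\le d_2,\quad \deg_yA\le3,\quad\deg_yB\le2 .
\]
Then for every integer $p\ge1$ there is a pair $(\widetilde H,\widetilde\omega)$ with $\nu$ oscillations whose total degrees satisfy
\[
\deg\widetilde H\le \frac{d_1}p+7p-1,\qquad \deg\widetilde\omega\le\frac{d_2}p+4p-1 .
\]
\end{lemma}

\begin{proof}
For $\tau>0$ consider the diffeomorphism $(X,Y)=\Sigma_\tau(x,y)=(x,x^p+\tau y)$ of $\R^2$. Define $H_\tau$ and $\omega_\tau$ by making in $H$ and $\omega$ the replacements
\[
x^{pl+r}y^j\mapsto Y^lX^r\Big(\frac{Y-X^p}\tau\Big)^j\quad(0\le r<p),\qquad dx\mapsto dX,\qquad dy\mapsto\frac{d(Y-X^p)}{\tau}.
\]
The image of $x^{pl+r}y^j$ has degree at most $l+p-1+pj$, and the image of $dy$ has degree at most $p-1$. This gives the stated bounds for the degrees.

The pullback by $\Sigma_\tau$ of the image of $x^{pl+r}y^j$ is $(x^p+\tau y)^lx^ry^j$. The pullbacks of the images of $dx$ and $dy$ are $dx$ and $dy$. Hence $H_\tau\circ\Sigma_\tau\to H$ and $\Sigma_\tau^*\omega_\tau\to\omega$ coefficientwise as $\tau\to0$. Let $\Phi$ be the embedding associated with $(H,\omega)$. By Lemma \ref{lem:stab}, for small $\tau$ the pair $(H_\tau,\omega_\tau)$ has $\nu$ oscillations, with embedding $\Sigma_\tau\circ\Phi$.
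\end{proof}

The second lemma is a standard count. We use it only to interpret our bounds.

\begin{lemma}\label{lem:dim}
Fix a period annulus of a polynomial $H$ with $\deg H\le n+1$, and let $m\ge n$. The Abelian integrals of the forms of degree at most $m$ span a space of dimension at most $d(n,m)$.
\end{lemma}

\begin{proof}
The integral depends only on $d\omega$, which ranges over a space of dimension $m(m+1)/2$. It vanishes for $\omega=Q\,dH$ with $\deg Q\le m-n$. If $dQ\wedge dH=0$, then $Q$ is constant on the ovals, so it is determined by its restriction to a line that cuts one of them transversally. Hence the kernel of $Q\mapsto dQ\wedge dH$ has dimension at most $m-n+1$, and its image has dimension at least $(m-n)(m-n+1)/2$. Subtracting this number from $m(m+1)/2$ gives $d(n,m)$.
\end{proof}

\section{Proof of Theorem \ref{teoA}}\label{sec:A}

The theorem will follow from two propositions. The first one puts $N$ copies of $J_k$ inside one integral. The second one turns this integral into an Abelian integral. Throughout the section we fix $c\in(0,1/2)$ and take $b$, $h_1$, $h_2$ and $k_0$ from Proposition \ref{prop:one}.

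Given $N\ge1$ and $0<q<1$, define
\[
D_q(s)=\prod_{j=1}^N(q^j+s),\qquad \alpha_q(s)=\frac{D_q(-s)}{D_q(s)}=\prod_{j=1}^N\beta\Big(\frac s{q^j}\Big).
\]
For $s\ge0$ we have $D_q(s)>0$ and $|\alpha_q(s)|\le1$. Put $e_j=(-1)^{N-j}$. Since $\beta(0)=1$ and $\beta(\infty)=-1$, for each fixed $s>0$ we get
\begin{equation}\label{eq:lim}
\lim_{q\to0}\alpha_q(s)=(-1)^N,\qquad \lim_{q\to0}\alpha_q(q^js)=e_j\,\beta(s),\quad j=1,\dots,N.
\end{equation}
We also write $d\mu=ds/\sqrt{s(1-s)}$ on $(0,1)$.

\begin{proposition}\label{prop:many}
Let $N\ge1$ and $k\ge k_0$. There exist $q\in(0,1)$ and a real polynomial $T$ of degree at most $k$ such that
\begin{equation}\label{eq:M}
M(h)=\int_0^1s^{k-1}\,T(s)\,\Psi\Big(\frac hs-\alpha_q(s)\Big)\,d\mu
\end{equation}
has at least $cNk$ sign changes in $(-1,1)$.
\end{proposition}

\begin{proof}
In this proof $N$ and $k$ are fixed and $q\to0$. We impose on the $k+1$ coefficients of $T$ the $k+1$ linear equations
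\begin{equation}\label{eq:mom}
T(0)=1,\qquad \int_0^1s^{k-1-l}\,T(s)\,\psi_l(\alpha_q(s))\,d\mu=0,\quad l=0,\dots,k-1 .
\end{equation}
By \eqref{eq:lim} and dominated convergence, this system tends to the one in which $\psi_l(\alpha_q(s))$ is replaced by the constant $\psi_l((-1)^N)$. These constants are nonzero by Proposition \ref{prop:one}(a). So the last $k$ equations of the limit system say that $T$ is $\mu$-orthogonal to all polynomials of degree less than $k$.

The solutions of these $k$ equations are the multiples of the shifted Chebyshev polynomial $\cos(k\arccos(1-2s))$, which equals $1$ at $s=0$. Hence the limit system is nonsingular. Therefore, for small $q$, system \eqref{eq:mom} has a unique solution $T_q$, and its coefficients stay bounded as $q\to0$.

Let $M_q$ be the function \eqref{eq:M} with $T=T_q$. By \eqref{eq:mom}, the Taylor polynomial of $\Psi$ does not contribute, and
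\[
M_q(h)=\int_0^1s^{k-1}\,T_q(s)\,R_k\Big(\frac hs,\alpha_q(s)\Big)\,d\mu .
\]
Fix $j\in\{1,\dots,N\}$ and $\xi\in[h_1,h_2]$, and take $h=e_jq^j\xi$. By \eqref{eq:bound}, the integral over $[1/2,1]$ is $\mathcal O(q^{jk})$. In the integral over $[0,1/2]$ we substitute $s=q^j\sigma$. We obtain
\[
\frac{M_q(e_jq^j\xi)}{q^{j(k-1/2)}}
=\int_0^{q^{-j}/2}\frac{T_q(q^j\sigma)}{\sqrt{1-q^j\sigma}}\;\sigma^{k-3/2}\,R_k\Big(\frac{e_j\xi}{\sigma},\alpha_q(q^j\sigma)\Big)\,d\sigma+\mathcal O(q^{j/2}).
\]
The first factor of the integrand is uniformly bounded and tends to $1$ for each $\sigma$. By \eqref{eq:bound}, the whole integrand is bounded by a multiple of $\min\{\sigma^{-1/2},\sigma^{-3/2}\}$ that does not depend on $q$. Thus \eqref{eq:lim}, \eqref{eq:odd} and dominated convergence give
\[
\lim_{q\to0}\frac{M_q(e_jq^j\xi)}{q^{j(k-1/2)}}=e_j\,J_k(\xi).
\]

By Proposition \ref{prop:one}(b), for small $q$ the function $M_q$ has at least $ck$ sign changes in each of the $N$ intervals $e_jq^j[h_1,h_2]$. These intervals lie in $(-1,1)$, and they are pairwise disjoint when $q<h_1/h_2$.
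\end{proof}

\begin{proposition}\label{prop:poly}
Let $N\ge1$, $k\ge k_0$ and $p\ge1$ be integers. There is a polynomial pair $(H,\omega)$ with $cNk$ oscillations such that
\[
\deg H\le\frac{3N+7}p+7p-1,\qquad \deg\omega\le\frac{2k+N+2}p+4p-1 .
\]
\end{proposition}

\begin{proof}
Fix $q$, $T$ and $M$ as in Proposition \ref{prop:many}. Write $D=D_q$, $\alpha=\alpha_q$ and $g(s)=s^{k-1}T(s)$, so that $\deg g\le2k-1$.

First we realize the sign changes on a cylinder. For $\eta>0$ put
\[
s=s(\theta)=\eta+\frac{1-\cos\theta}2,\qquad G(\theta,v)=s\,\big(P(v)+\alpha(s)\big),\qquad \Omega=g(s)\,v\,d\theta .
\]
The function $G$ is admissible on $\mathcal S_L$ as soon as $\eta(P(L)-1)>1$. Its level curves are $v=\Psi(h/s-\alpha(s))$, so
\[
I_{G,\Omega}(h)=\int_0^{2\pi}g(s)\,\Psi\Big(\frac hs-\alpha(s)\Big)\,d\theta .
\]
For fixed $h$ the integrand is a continuous function of $s>0$. It is $\mathcal O(s^{k-4/3})$ as $s\to0$, so it extends continuously to $s=0$. When $\eta=0$ we have $d\theta=d\mu$ for $0<\theta<\pi$. Therefore $I_{G,\Omega}(h)\to2M(h)$ as $\eta\to0$. We fix $\eta$, and then $L$, so that $G$ is admissible and $I_{G,\Omega}$ has at least $cNk$ sign changes in $(-1,1)$.

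Next we pass to the plane and remove the denominator of $\alpha$. For $\delta>0$ define the polynomials in $(x,y)$
\[
S=\eta+\frac{1-x}2,\qquad U=\frac{x^2+y^2-1}{\delta^2},\qquad V=\frac{D(S)\,U-1}{\delta},
\]
and set
\begin{equation}\label{eq:H}
H_\delta=S\,\big(P(V)+D(-S)\,U\big),\qquad \omega_\delta=g(S)\,V\,(x\,dy-y\,dx).
\end{equation}
Consider the map
\[
\Phi_\delta(\theta,v)=(\varrho\cos\theta,\varrho\sin\theta),\qquad \varrho=\Big(1+\delta^2\,\frac{1+\delta v}{D(s(\theta))}\Big)^{1/2}.
\]
For small $\delta$ it is an embedding of $\mathcal S_L$, because $\varrho>0$ and $\partial\varrho/\partial v>0$. With errors measured in the $C^1$ norm on $\mathcal S_L$, we have $\varrho=1+\mathcal O(\delta^2)$ and
\[
S\circ\Phi_\delta=s+\mathcal O(\delta^2),\qquad U\circ\Phi_\delta=\frac{1+\delta v}{D(s)} .
\]
It follows that
\[
V\circ\Phi_\delta=\frac{(1+\mathcal O(\delta^2))(1+\delta v)-1}{\delta}=v+\mathcal O(\delta),\qquad
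\big(D(-S)U\big)\circ\Phi_\delta=\alpha(s)+\mathcal O(\delta).
\]
Moreover, $\Phi_\delta^*(x\,dy-y\,dx)=\varrho^2d\theta$. Hence $H_\delta\circ\Phi_\delta\to G$ in $C^1$ and $\Phi_\delta^*\omega_\delta\to\Omega$ uniformly as $\delta\to0$. By Lemma \ref{lem:stab}, the pair \eqref{eq:H} has $cNk$ oscillations for some small $\delta$, which we fix.

Finally we lower the degrees. We have $\deg_xV\le N+2$ and $\deg_yV\le2$. So the pair \eqref{eq:H} satisfies the hypotheses of Lemma \ref{lem:shear} with $d_1=3N+7$ and $d_2=2k+N+2$, and that lemma gives the required pair.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teoA}]
Choose $c\in(0,1/2)$ with $c/4000>C$. Given $n\ge70$, put
\[
p=\Big[\frac n{10}\Big],\qquad N=p^2,\qquad k=\Big[\frac{5p^2}2\Big].
\]
For large $n$ we have $k\ge k_0$. Since $p\ge7$, Proposition \ref{prop:poly} gives a pair $(H,\omega)$ with
\[
\deg H\le10p-1+\frac7p\le n,\qquad \deg\omega\le10p-1+\frac2p\le n .
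\]
Its number of oscillations is
\[
cNk=\Big(\frac{c}{4000}+o(1)\Big)n^4,
\]
which exceeds $Cn^4$ for large $n$. Lemma \ref{lem:simple} gives the required simple zeros for every polynomial of degree $n+1$ close enough to $H$. These polynomials form a nonempty open set. The statement about limit cycles follows from Proposition \ref{prop:PP}, because the ovals of a period annulus are nested.
\end{proof}

\section{Proof of Theorem \ref{teoB}}\label{sec:B}

The number $k_0$ in Proposition \ref{prop:poly} depends only on $c$, and the bound for $\deg H$ does not involve $k$. So we can spend the additional degree of the form on a larger $k$.

Choose $c\in(0,1/2)$ with $c/4>C$, and then $m_0\ge k_0$ with $(1-1/m_0)\,c/4\ge C$. Let $n\ge70$ and $m\ge\max\{n,m_0\}$, and put
\[
p=\Big[\frac n{10}\Big],\qquad N=p^2,\qquad k=\Big[\frac{p(2m-n)}4\Big].
\]
Since $p(2m-n)/4\ge7m/4\ge m_0$, we have
\[
k\ge k_0\qquad\text{and}\qquad k\ge\Big(1-\frac1{m_0}\Big)\frac{p(2m-n)}4 .
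\]
The pair given by Proposition \ref{prop:poly} satisfies $\deg H\le n$, as before, and
\[
\deg\omega\le m-\frac n2+5p-1+\frac2p\le m .
\]
By Lemma \ref{lem:simple},
\[
\mathcal Z(n,m)\ge cNk\ge C\,p^3(2m-n),
\]
which is the first assertion. For the second one, observe that
\[
\frac{p^3(2m-n)}{n^2\,d(n,m)}=\frac{2p^3}{n^3}\cdot\frac{2m-n}{2m-n+1}\longrightarrow\frac1{500}\qquad\text{as } n\to\infty,
\]
uniformly in $m\ge n$. It is enough to take $500/4001<C<1/8$. \qed

\section*{Appendix: Proof of Proposition \ref{prop:one}}

For $t>0$ consider the rational functions
\[
\varphi_t(s)=\beta(s)+it,\qquad f_t(s)=s\,\varphi_t(s)=2-s-\frac2{1+s}+its .
\]
Since $\im\beta(s)=-2\im s/|1+s|^2$, we have
\begin{equation}\label{eq:phi}
\im\varphi_t(s)\ge t\qquad\text{when }\im s\le0,\ s\ne-1 .
\end{equation}

\medskip
\noindent\textbf{The moving root.}
The equation $f_t(s)=h$ is equivalent to
\begin{equation}\label{eq:quad}
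(1-it)s^2-(1-h+it)s+h=0 .
\end{equation}
For $t,h>0$ it has no real root. Indeed, for real $s$ the imaginary part of the left-hand side is $-ts(s+1)$, and at $s=0$ and $s=-1$ the left-hand side equals $h$ and $2$, respectively.

For small $h>0$ one root is close to $(1+it)/(1-it)$, which lies in the upper half-plane. The other one is $h/(1+it)+\mathcal O(h^2)$, which lies in the open fourth quadrant. By continuity, for all $t,h>0$ there is exactly one root $a=a(t,h)$ in the lower half-plane. It is simple, so it depends analytically on $(t,h)$.

If $a=-iy$ with $y>0$, the imaginary part of \eqref{eq:quad} gives $h=1+ty>1$. Hence $a$ stays in the open fourth quadrant for $0<h<1$, which we assume from now on. Then $\arg(1+a)\in(-\pi/2,0)$, and so
\[
\im f_t'(a)=t+\im\frac{2}{(1+a)^2}>t .
\]
Put $\Lambda(t,h)=i/f_t'(a)$. Differentiating $f_t(a)=h$ with respect to $t$, and using $a=h/\varphi_t(a)$ and \eqref{eq:phi}, we obtain
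\begin{equation}\label{eq:a}
\frac{\partial}{\partial t}\log a=-\Lambda,\qquad \re\Lambda>0,\qquad |\Lambda|\le\frac1t,\qquad |a|\le\frac ht .
\end{equation}
Logarithms, arguments and powers of $a$ and $\Lambda$ are the principal ones.

\medskip
\noindent\textbf{Choice of the constants.}
For $t=0$ and $3-2\sqrt2<h<1$, the roots of \eqref{eq:quad} are
\[
\sqrt h\,e^{\pm i\vartheta(h)},\qquad \vartheta(h)=\arccos\frac{1-h}{2\sqrt h}.
\]
On this interval $\vartheta$ increases from $0$ to $\pi/2$, and $\sqrt h>h$. Take $c'\in(c,1/2)$ and $[h_1,h_2]\subset(3-2\sqrt2,1)$ with $\vartheta(h_2)-\vartheta(h_1)>\pi c'$.

As $t\to0$, the root $a(t,h)$ tends to $\sqrt h\,e^{-i\vartheta(h)}$ uniformly on $[h_1,h_2]$. Hence for all small $b>0$ the function $a_0(h)=a(b,h)$ satisfies
\begin{equation}\label{eq:choice}
|a_0(h)|>h\quad\text{on }[h_1,h_2],\qquad \arg a_0(h_1)-\arg a_0(h_2)>\pi c' .
\end{equation}
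We have $\Psi(u)=\Psi_1(u/b)$, where $\Psi_1$ does not depend on $b$, is analytic on $\R$ and is not a polynomial. The real zeros of all the derivatives of $\Psi_1$ form a countable set. We fix a small $b$ such that $\pm1/b$ are outside this set. This gives statement (a).

In the rest of the proof $h\in[h_1,h_2]$, $t\ge b$ and $k\geq2$. The constants in the estimates do not depend on $h$, $t$ or $k$.

\medskip
\noindent\textbf{The residue computation.}
For real $s\ne-1$ we have $|\im(h-f_t(s))|=t|s|\ge b|s|$. For real $s$ close to $0$ we also have $\re(h-f_t(s))=h-s\beta(s)\ge h_1/2$. So there is $c_1>0$ with
\begin{equation}\label{eq:den}
|h-f_t(s)|\ge c_1(1+|s|)\qquad\text{for real } s\neq-1 .
\end{equation}
We substitute \eqref{eq:rem} in \eqref{eq:J}. By \eqref{eq:phi} and \eqref{eq:den} we can apply Fubini's theorem, and we get
\[
J_k(h)=h^k\,\re\int_b^\infty W(t)\int_0^\infty F(s)\,ds\,dt,\qquad
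F(s)=\frac{s^{-1/2}}{\varphi_t(s)^k\,(h-f_t(s))}.
\]

Extend $F$ to the closed lower half-plane, taking $\arg s\in[-\pi,0]$. It is $\mathcal O(|s|^{-1/2})$ at the origin and $\mathcal O(|s|^{-3/2})$ at infinity, and its singularity at $s=-1$ is removable. By \eqref{eq:phi}, its only pole is $a$. Put $\kappa=k-1/2$. Since $\varphi_t(a)=h/a$, the residue theorem gives
\[
\int_{-\infty}^\infty F(s)\,ds=-2\pi i\operatorname{Res}(F,a)=2\pi\,h^{-k}\,\Lambda\,a^{\kappa}.
\]
On the negative real axis $|\beta|\ge1$, and hence $|\varphi_t|^k\ge1+t^2$. Together with \eqref{eq:den}, this shows that
\[
\int_{-\infty}^0|F(s)|\,ds\le\frac{\pi}{c_1(1+t^2)} .
\]
Since $W(t)/(1+t^2)$ is integrable, we conclude that
\begin{equation}\label{eq:split}
J_k(h)=\re K_k(h)+\mathcal O(h^k),\qquad K_k(h)=2\pi\int_b^\infty W(t)\,\Lambda(t,h)\,a(t,h)^\kappa\,dt .
\end{equation}

\medskip
\noindent\textbf{The behavior for large $k$.}
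Write $\Lambda_0(h)=\Lambda(b,h)$, and let $\lambda>0$ be the minimum of $\re\Lambda$ on $[b,b+1]\times[h_1,h_2]$. By \eqref{eq:a},
\[
\Big(\frac{a(t,h)}{a_0(h)}\Big)^\kappa=\exp\Big(-\kappa\int_b^t\Lambda(u,h)\,du\Big).
\]
For $t\ge b+1$ we have $|a/a_0|\le e^{-\lambda}$, and also $|a/a_0|\le1/t$ by \eqref{eq:a} and \eqref{eq:choice}. So the contribution of these values of $t$ to $a_0^{-\kappa}K_k$ is at most
\[
2\pi e^{-\lambda(\kappa-1)}\int_{b+1}^\infty W(t)\,t^{-2}\,dt,
\]
which is exponentially small in $k$.

On $[b,b+1]$ we substitute $t=b+r/\kappa$. The corresponding integrand of $\kappa^{3/2}a_0^{-\kappa}K_k$ is bounded by a constant multiple of $\sqrt r\,e^{-\lambda r}$. As $k\to\infty$ it tends to $2\pi w_0\Lambda_0\sqrt r\,e^{-\Lambda_0r}$, uniformly for bounded $r$ and $h\in[h_1,h_2]$. Therefore, uniformly in $h$,
\[
\lim_{k\to\infty}\kappa^{3/2}a_0^{-\kappa}K_k
=2\pi w_0\Lambda_0\int_0^\infty\sqrt r\,e^{-\Lambda_0r}\,dr=\pi^{3/2}w_0\,\Lambda_0^{-1/2}.
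\]
By \eqref{eq:choice}, the maximum of $h/|a_0(h)|$ on $[h_1,h_2]$ is less than $1$. So the error in \eqref{eq:split} is $o(\kappa^{-3/2}|a_0|^\kappa)$. Thus, uniformly on $[h_1,h_2]$,
\begin{equation}\label{eq:asy}
J_k(h)=\frac{\pi^{3/2}w_0\,|a_0(h)|^\kappa}{\kappa^{3/2}\,|\Lambda_0(h)|^{1/2}}\,\big(\cos\Theta_k(h)+o(1)\big),
\qquad \Theta_k=\kappa\arg a_0-\frac12\arg\Lambda_0 .
\end{equation}

The function $\Theta_k$ is continuous. By \eqref{eq:choice} and $|\arg\Lambda_0|<\pi/2$,
\[
\Theta_k(h_1)-\Theta_k(h_2)>\pi c'\kappa-\frac\pi2>\pi(ck+2)
\]
for large $k$. Hence $\Theta_k$ passes through at least $ck+1$ consecutive multiples of $\pi$ below $\Theta_k(h_1)$. Taking them in decreasing order, the first points at which they are attained form an increasing sequence. By \eqref{eq:asy}, for large $k$ the values of $J_k$ at these points are nonzero and alternate in sign. This proves statement (b). \qed

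\end{document}
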